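# Equivariant Poincaré duality for full quantum flag manifolds of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the full quantum flag manifold of every simply connected compact semisimple Lie group is Poincaré dual to itself, equivariantly for the Drinfeld double. This was known for $SU_q(2)$ and $SU_q(3)$. We also determine the $K_q$-equivariant $KK$-class of every quantum flag manifold. For the discrete dual of $K_q$ we obtain the Baum–Connes conjecture with trivial coefficients, and split injectivity of the assembly map with arbitrary coefficients.

## 1. Introduction

Let $K$ be a simply connected compact semisimple Lie group with maximal torus $T$ and Weyl group $W$, and put $N=|W|$. For $0<q\le 1$ let $K_q$ be its standard deformation and $G=\mathsf D(K_q)$ the Drinfeld double. Write $\boxtimes$ for the braided tensor product, and put
$$A=C(K_q/T).$$

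**Previous results.**

* For $K=SU(2)$, Nest and Voigt proved that $A$ is equivariantly Poincaré dual to itself [NV, Theorem 6.5]. Voigt [V1] then proved $A\cong\mathbb C^2$ in $KK^G$ and deduced the strong Baum–Connes conjecture for the dual of $SU_q(2)$.
* For $K=SU(3)$, Voigt and Yuncken [VY] proved Poincaré duality and the Baum–Connes conjecture with trivial coefficients. They use an analytic BGG complex, one ingredient of which they could not construct for general $SU(n)$.
* For general $K$, the class of $A$ is known non-equivariantly and $T$-equivariantly [NT2, Y]. The Dirac operator of [NT1] gives $K_q$-equivariant cycles on $A$. As explained in the introduction of [VY], its direct use yields only multiples of the fundamental class.

To my knowledge, for $q<1$ the duality was open for all simple groups other than $SU(2)$ and $SU(3)$. The following results hold for all $K$ and all $0<q\le1$.

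**Theorem A.** *In $KK^{K_q}$ we have $A\cong\mathbb C^{N}$. More generally, $C(K_q/L_q)\cong \mathbb C^{|W/W_L|}$ for every standard Levi subgroup $L\subset K$.*

**Theorem B.** *There are an idempotent $\gamma\in KK^G(\mathbb C,\mathbb C)$, restricting to $1$ over $K_q$, and morphisms $\mathsf a\colon A\to\mathbb C^N$ and $\mathsf b\colon\mathbb C^N\to A$ in $KK^G$ such that*
$$\mathsf b\mathsf a=1_A,\qquad \mathsf a\mathsf b=\operatorname{diag}(\gamma,\dots,\gamma).$$
*The algebra $A$ is equivariantly Poincaré dual to itself in the sense of [NV, Definition 6.1]: there is a natural isomorphism*
$$KK^G_*(A\boxtimes X,Y)\cong KK^G_*(X,A\boxtimes Y)$$
*for all $G$-algebras $X,Y$. The same holds in $KK^{K_q}$ for all $K_q$-algebras $X,Y$.*

**Corollary C.** *The Meyer–Nest assembly map for the discrete dual of $K_q$ is an isomorphism for trivial coefficients. It is split injective for all coefficients.*

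We do not assert that $\gamma=1$, which should not be expected in higher rank because of property (T) [Ar]. Nor do we assert $G$-equivariant duality for partial flag manifolds.

**Method.** The projections onto holomorphic sections of the powers of an ample line bundle define a class in $KK_1^{K_q}(A,c_0(\mathbb N))$. This class is annihilated by a monic polynomial in the shift, so it vanishes. A null-homotopy then produces the fundamental class of $A$, and Theorem A follows. Equivariance under $G$ is obtained afterwards, using the Borel subgroup of $G$.

The asymptotics of these projections are a quantum form of Berezin–Toeplitz quantization. This was studied by Bhattacharjee, Giselsson and Neshveyev [BGN], who conjectured a Clebsch–Gordan estimate of the type in Lemma 3.2(a) and verified cases of it for $SU(n)$. We prove what we need in all types.

## 2. Notation and quoted results

### 2.1. Kasparov theory

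We follow the conventions of [NV]. Coactions are on the left and $C^*$-algebras are separable. We write Kasparov products as compositions, from right to left. The thick subcategory generated by $X$ is denoted $\operatorname{thick}(X)$. All quantum groups below are regular and coamenable, hence strongly regular. We use the following results.

**(K1)** The category $KK^H$ is triangulated, and every split exact stable homotopy functor on $H$-algebras factors through it. Restriction and induction are triangulated functors, and induction can be done in stages [NV, 2.7, 4.4, 4.5 and §4].

**(K2)** For a closed quantum subgroup $H\subset K_q$, the map $x\mapsto\epsilon\circ\operatorname{res}(x)$ is an isomorphism $KK^{K_q}(X,C(K_q/H))\to KK^H(X,\mathbb C)$. Here $\epsilon$ is the counit [NV, 4.7].

**(K3)** Since $K_q$ is open in $G$, we have $KK^G_*(\operatorname{ind}_{K_q}^GX,Y)\cong KK_*^{K_q}(X,\operatorname{res}Y)$ [Ki1]; see also [V2].

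**(K4)** The product $\boxtimes$ gives biadditive bifunctors $KK^G\times KK^G\to KK^G$ and $KK^G\times KK^{K_q}\to KK^{K_q}$, with unit $\mathbb C$ [NV, 4.8–4.10].

**(K5)** For a closed quantum subgroup $H'\subset H$, the reduced crossed product of $C_0(H/H')$ by $H$ is Morita equivalent to $C_r^*(H')$, equivariantly for the dual coactions of $C_r^*(H)^{\rm cop}$ [Va], [NV, 2.6].

### 2.2. Representations

In the rest of §2 and in §§3–4, $K$ may be any nonabelian compact connected Lie group with simply connected commutator subgroup. This class includes the Levi subgroups other than $T$. For the standard facts below see [NT3].

There is an isomorphism $K_q\cong K_{1/q}$ preserving $T$ and the standard Levi subgroups. **From now on we assume $q\ge1$.**

Let $\Lambda=\widehat T$, let $\alpha_i$ be the simple roots, and put $q_i=q^{(\alpha_i,\alpha_i)/2}$. Fix $\rho\in\Lambda$ with $(\rho,\alpha_i^\vee)=1$ for all $i$. For $q>1$ the generators of $U_q(\mathfrak g)$ satisfy
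$$[E_i,F_j]=\delta_{ij}\frac{k_i-k_i^{-1}}{q_i-q_i^{-1}},\qquad F_i^*=k_i^{-1}E_i,$$
$$\Delta E_i=E_i\otimes1+k_i\otimes E_i,\qquad \Delta F_i=F_i\otimes k_i^{-1}+1\otimes F_i,$$
and $k_i$ acts by $q^{(\alpha_i,\mu)}$ in weight $\mu$.

*Modules* are finite dimensional and unitary, with weights in $\Lambda$ and weight spaces $V(\mu)$. For dominant $\lambda$, let $V_\lambda$ be the irreducible module with unit highest weight vector $\xi_\lambda$. The expressions "$\lambda\to\infty$" and "$\lambda$ large" always refer to $\min_i(\lambda,\alpha_i^\vee)$.

Put $R(T)=\mathbb Z[\Lambda]$ and $R=R(T)^W$. The Weyl character formula defines an $R$-linear map
$$\chi\colon R(T)\to R,\qquad \chi(r)=\frac{\sum_w\operatorname{sgn}(w)\,w(e^\rho r)}{\sum_w\operatorname{sgn}(w)\,e^{w\rho}},$$
with $\chi(e^\lambda)=\operatorname{ch}V_\lambda$ for dominant $\lambda$.

**(R)** The $R$-module $R(T)$ is free of rank $N$, and $R(L)$ is free of rank $|W/W_L|$ [St]. The pairing $(r,r')\mapsto\chi(rr')$ on $R(T)$ is perfect over $R$ [KL, Proposition 1.6].

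### 2.3. Line bundles

The Hopf $*$-algebra $\mathcal O\subset C(K_q)$ is spanned by the coefficients $c_{f,v}(X)=f(Xv)$, where $v\in V$ and $f\in V^*$. They satisfy $c_{f,v}c_{g,w}=c_{f\otimes g,v\otimes w}$.

Give $V^*$ the Hilbert norm $f\mapsto\|f\circ\theta\|$, where $\theta$ is the positive group-like element for which the Schur orthogonality relations read
$$\langle c_{f,v},c_{f',v'}\rangle_{L^2(K_q)}=d_V^{-1}\langle f,f'\rangle\langle v,v'\rangle\qquad(V\text{ irreducible}).\tag{1}$$
Here $d_V$ is the quantum dimension, which is additive and multiplicative. Then $V^*$ is a unitary left comodule, and $V\mapsto V^*$ respects tensor products and orthogonal sums. We identify $KK^{K_q}(\mathbb C,\mathbb C)$ with $R$ by $[V^*]\mapsto \operatorname{ch}V$.

Let $\mathcal O_\mu$ be the span of the $c_{f,v}$ with $v$ of weight $\mu$. Let $\mathcal E_\mu$ and $H_\mu$ be its closures in $C(K_q)$ and $L^2(K_q)$. Thus $\mathcal E_0=A$, and $A$ acts covariantly on $H_\mu$ by left multiplication.

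The right action of $T$ on the Yetter–Drinfeld algebra $C(K_q)$ commutes with both coactions. So its spectral subspaces $\mathcal E_\mu$ are $G$-equivariant Hilbert $A$-bimodules. They are finitely generated projective, and $\mathcal E_\mu\otimes_A\mathcal E_{\mu'}\cong\mathcal E_{\mu+\mu'}$. Thus $e^\mu\mapsto\mathcal E_\mu$ defines a ring homomorphism
$$R(T)\to KK^G(A,A),\qquad r\mapsto[[r]].$$
Let $[r]\in KK^G(\mathbb C,A)$ be the composite of $[[r]]$ with the unit. We use the same symbols after restriction to $K_q$. The fibre of $\mathcal E_\mu$ at $\epsilon$ is the character $e^\mu$. So by (K2), $r\mapsto[r]$ is an $R$-linear isomorphism $R(T)\to KK^{K_q}(\mathbb C,A)$.

## 3. The Szegő projection

**Lemma 3.1.** *Let $q>1$, and let $\nu\ne0$ be a sum of simple roots. There is a constant $C$ such that, for all large $\lambda$,*
$$\|\eta\|^2\le C\sum_i\|k_i^{-1}E_i\eta\|^2\qquad\text{for all }\eta\in V_\lambda(\lambda-\nu).$$

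*Proof.* Consider a vector $l$ steps below the top of an $\mathfrak{sl}_2$-string of highest weight $m$ for the root $\alpha_i$. On it, $F_i^*F_i$ acts by
$$q_i^{-(m-2l)}[l+1]_{q_i}[m-l]_{q_i}\le q_i^{2l+1}(q_i-q_i^{-1})^{-2}.$$
In weight $\lambda-\nu'$, the number $l$ is at most the height of $\nu'$. Hence for each polynomial $y$ in the $F_i$,
$$\sup_\lambda\|y\xi_\lambda\|<\infty.\tag{2}$$

Let $U^-_\nu$ be the finite dimensional space of such polynomials of weight $-\nu$. For dominant $\sigma',\sigma$, embed $V_{\sigma'+\sigma}$ isometrically in $V_{\sigma'}\otimes V_\sigma$ by $\xi_{\sigma'+\sigma}\mapsto\xi_{\sigma'}\otimes\xi_\sigma$. By the formula for $\Delta F_i$, the component of $y(\xi_{\sigma'}\otimes\xi_\sigma)$ in $\xi_{\sigma'}\otimes V_\sigma$ is $\xi_{\sigma'}\otimes y\xi_\sigma$. Therefore
$$\|y\xi_{\sigma'+\sigma}\|\ge\|y\xi_\sigma\|\qquad(y\in U_\nu^-).\tag{3}$$

Choose $\sigma$ for which the kernel of $y\mapsto y\xi_\sigma$ on $U^-_\nu$ has minimal dimension. Choose $y_l\in U_\nu^-$ such that the $y_l\xi_\sigma$ form an orthonormal basis of $V_\sigma(\sigma-\nu)$, and write $y_l=\sum_iF_iy_{li}$.

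Suppose $\lambda-\sigma$ is dominant. By (3) and minimality, the kernels for $\lambda$ and $\sigma$ agree. So every $\eta\in V_\lambda(\lambda-\nu)$ has the form $\sum_l z_ly_l\xi_\lambda$, and $\sum_l|z_l|^2\le\|\eta\|^2$ by (3). Using (2) we get
$$\|\eta\|^2\le\sum_{l,i}|z_l|\,|\langle y_{li}\xi_\lambda,F_i^*\eta\rangle|\le C'\|\eta\|\sum_i\|F_i^*\eta\|,$$
with $C'$ independent of $\lambda$. ∎

Fix a module $V$ with an orthonormal basis $v_1,\dots,v_d$ of weights $\mu_1,\dots,\mu_d$. Let $Z_\lambda\subset V\otimes V_\lambda$ and $Z'_\lambda\subset V_\lambda\otimes V$ be the joint kernels of the $E_i$.

**Lemma 3.2.**

(a) *For each $v\in V$, $\operatorname{dist}(v\otimes\xi_\lambda,Z_\lambda)\to0$ as $\lambda\to\infty$.*

(b) *For large $\lambda$, the orthogonal projection $Z'_\lambda\to\xi_\lambda\otimes V$ is bijective, and its inverse is bounded uniformly in $\lambda$.*

*Proof.* We have $\operatorname{ch}V\cdot\chi(e^\lambda)=\sum_j\chi(e^{\lambda+\mu_j})$. So for large $\lambda$ both tensor products are isomorphic to $\bigoplus_jV_{\lambda+\mu_j}$, and $\dim Z_\lambda=\dim Z_\lambda'=d$.

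Write an element of $Z_\lambda$ or $Z'_\lambda$ as $x=\sum_\nu x_\nu$, where the $V_\lambda$-leg of $x_\nu$ has weight $\lambda-\nu$. Only the finitely many $\nu=\mu_j-\mu_l$ can occur.

Suppose $q>1$. The equation $E_ix=0$ gives
$$(1\otimes k_i^{-1}E_i)x_\nu=-(k_i^{-1}E_i\otimes k_i^{-1})x_{\nu-\alpha_i}\qquad(x\in Z_\lambda),$$
$$(k_i^{-1}E_i\otimes1)x_\nu=-(1\otimes E_i)x_{\nu-\alpha_i}\qquad(x\in Z'_\lambda).$$
On the right of the first equation, $k_i^{-1}$ acts on the second leg by $q^{-(\alpha_i,\lambda-\nu+\alpha_i)}$, which tends to $0$. Lemma 3.1 therefore gives $\|x-x_0\|\le o(1)\|x\|$ uniformly on $Z_\lambda$. By dimension, $x\mapsto x_0$ maps $Z_\lambda$ onto $V\otimes\xi_\lambda$, and (a) follows.

The second equation and Lemma 3.1 give $\|x_\nu\|\le C\sum_i\|x_{\nu-\alpha_i}\|$ for $\nu\ne0$. By induction on the height of $\nu$, we get $\|x\|\le C'\|x_0\|$ on $Z'_\lambda$. This proves (b).

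For $q=1$, the Casimir element gives, with suitably normalized root vectors,
$$2\sum_{\alpha>0}\|E_\alpha\eta\|^2=\big(2(\lambda+\rho,\nu)-(\nu,\nu)\big)\|\eta\|^2\qquad(\eta\in V_\lambda(\lambda-\nu)).$$
Since $(1\otimes E_\alpha)x=-(E_\alpha\otimes1)x$ on $Z_\lambda$, we again get $\|x-x_0\|\le o(1)\|x\|$. This proves (a), and (b) follows by flipping the factors. ∎

By (1), the formula $X\cdot c_{f,v}=c_{f,Xv}$ defines a $*$-representation of $U_q(\mathfrak g)$ on $\mathcal O\subset L^2(K_q)$. Let $\Pi$ be the projection onto the closure of the joint kernel of the $E_i$, and let $\Pi_\lambda$ be its restriction to $H_\lambda$.

The projection $\Pi_\lambda$ is $K_q$-invariant. For dominant $\lambda$ its range is $\{c_{g,\xi_\lambda}:g\in V_\lambda^*\}$, which has class $\chi(e^\lambda)\in R$. For other $\lambda$ it is zero.

**Proposition 3.3.**

(a) *For $a\in\mathcal E_\mu$, regarded as an operator $H_\lambda\to H_{\lambda+\mu}$, we have $\|\Pi_{\lambda+\mu}a-a\Pi_\lambda\|\to0$ as $\lambda\to\infty$.*

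(b) *Put $\Pi'_\lambda=\bigoplus_j\Pi_{\lambda+\mu_j}$. There are uniformly bounded equivariant operators*
$$\Psi_\lambda\colon H_\lambda\otimes V^*\to\bigoplus_jH_{\lambda+\mu_j},\qquad \Psi_\lambda=\Pi_\lambda'\Psi_\lambda(\Pi_\lambda\otimes1),$$
*with $\|[\Psi_\lambda,a]\|\to0$ for $a\in A$. For large $\lambda$, the operator $\Psi_\lambda$ maps the range of $\Pi_\lambda\otimes1$ bijectively onto that of $\Pi'_\lambda$, with uniformly bounded inverse.*

*Proof.* (a) By density we may take $a=c_{f,v}$ with $v\in V(\mu)$. Let $y=c_{g,\xi_\lambda}$, and consider the map
$$M\colon V\otimes V_\lambda\to L^2(K_q),\qquad M(z)=c_{f\otimes g,z}.$$
By (1), $\|c_{g,w}\|_2=\|y\|_2\|w\|$ for $w\in V_\lambda$. Hence $\|M\|\le C\|y\|_2$, where $C=\sum_j\|c_{f,v_j}\|_{C(K_q)}$. Moreover $M(Z_\lambda)\subset\operatorname{ran}\Pi$ and $M(v\otimes\xi_\lambda)=ay$. So
$$\|(1-\Pi_{\lambda+\mu})a\Pi_\lambda\|\le C\operatorname{dist}(v\otimes\xi_\lambda,Z_\lambda)\to0.$$
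Applying this to $a^*$ and taking adjoints gives $\|\Pi_{\lambda+\mu}a(1-\Pi_\lambda)\|\to0$.

(b) Define $M_\lambda(y\otimes f)=(y\,c_{f,v_j})_j$. Right multiplication by an element of $\mathcal O$ is bounded on $L^2(K_q)$, so the $M_\lambda$ are uniformly bounded. They are equivariant and commute with $A$. Put $\Psi_\lambda=\Pi'_\lambda M_\lambda(\Pi_\lambda\otimes1)$. It asymptotically commutes with $A$ by (a). For large $\lambda$ the two projections have equal rank, so it remains to prove a uniform lower bound.

Identify the range of $\Pi_\lambda\otimes1$ with $(V_\lambda\otimes V)^*$, and write $\hat g$ for the vector corresponding to $g$. Then
$$\|\hat g\|^2=d_{V_\lambda}^{-1}\|g\|^2,\qquad\Psi_\lambda\hat g=(c_{g,z_j})_j,$$
where $z_j$ is the orthogonal projection of $\xi_\lambda\otimes v_j$ to $Z'_\lambda$.

Let $x_1,\dots,x_d$ be an orthonormal weight basis of $Z'_\lambda$. By Lemma 3.2(b), applied to the adjoint map, each $x_l$ is a combination of the $z_j$ with uniformly bounded coefficients. The $x_l$ generate mutually orthogonal irreducible summands $Y_l$ of $V_\lambda\otimes V$. These summands span, and $d_{Y_l}\le d_{V_\lambda}d_V$. Thus, for a constant $C$ independent of $\lambda$,
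$$C\|\Psi_\lambda\hat g\|^2\ge\sum_l\|c_{g,x_l}\|_2^2=\sum_l\frac{\|g|_{Y_l}\|^2}{d_{Y_l}}\ge\frac{\|\hat g\|^2}{d_V}.\qquad∎$$

## 4. The fundamental class

Let $c_0=c_0(\{0,1,2,\dots\})$, with the trivial coaction. We describe $KK_1$ by ungraded cycles.

A *Toeplitz sequence* consists of unital covariant representations $\mathcal H_n$ of $A$, together with invariant finite rank projections $p_n$ such that $\|[p_n,a]\|\to0$ for all $a\in A$. The Hilbert $c_0$-module with fibres $\mathcal H_n$ and the operator $(2p_n-1)_n$ define a class
$$[\mathcal H_n,p_n]\in KK_1^{K_q}(A,c_0).$$
Replacing finitely many $p_n$ by $0$ is a compact perturbation, and makes those terms degenerate. So changing finitely many terms does not change the class.

**Lemma 4.1.** *Let $(\mathcal H_n,p_n)$ and $(\mathcal H_n',p'_n)$ be Toeplitz sequences. Let $\Psi_n=p_n'\Psi_np_n$ be uniformly bounded equivariant operators that asymptotically commute with $A$. Suppose that for large $n$ they are isomorphisms $\operatorname{ran}p_n\to\operatorname{ran}p'_n$ with uniformly bounded inverses. Then the two classes agree.*

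*Proof.* Discard finitely many terms. The polar part of $\Psi_n$ is then $u_n=\Psi_nh(\Psi_n^*\Psi_n)$ for a fixed continuous function $h$. So it is equivariant and asymptotically commutes with $A$. The projections
$$\begin{pmatrix}\cos^2t\;p_n&\cos t\sin t\;u_n^*\\ \cos t\sin t\;u_n&\sin^2t\;p'_n\end{pmatrix},\qquad0\le t\le\pi/2,$$
give an operator homotopy from $p_n\oplus0$ to $0\oplus p'_n$. ∎

By Proposition 3.3(a), each $\mu\in\Lambda$ gives a class
$$x_\mu=[H_{n\rho+\mu},\Pi_{n\rho+\mu}]\in KK_1^{K_q}(A,c_0).$$

**Proposition 4.2.** *We have $x_0=0$.*

*Proof.* A column-finite matrix of finite dimensional unitary comodules defines an equivariant correspondence from $c_0$ to itself, with compact left action. Composition of such correspondences is matrix multiplication. Taking differences, and using the basis $1,s,s^2,\dots$ of the polynomial ring $R[s]$, we obtain a unital ring homomorphism
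$$\operatorname{End}_R(R[s])\to KK^{K_q}(c_0,c_0).$$
Hence $KK_1^{K_q}(A,c_0)$ is a left module over $\operatorname{End}_R(R[s])$.

Multiplication by $s$ shifts a Toeplitz sequence one step to the right. Multiplication by $\operatorname{ch}V$ replaces it by $(\mathcal H_n\otimes V^*,p_n\otimes1)$. Using Proposition 3.3(b) and Lemma 4.1 for the second identity, we obtain
$$s\cdot x_\mu=x_{\mu-\rho},\qquad \operatorname{ch}V\cdot x_\mu=\sum_jx_{\mu+\mu_j}.$$
So the additive map $R(T)\to KK_1^{K_q}(A,c_0)$ with $e^\mu\mapsto x_\mu$ is $R$-linear, and it turns multiplication by $e^{-\rho}$ into multiplication by $s$.

The monic polynomial
$$m(s)=\prod_{w\in W}(s-e^{-w\rho})$$
has coefficients in $R$ and vanishes at $e^{-\rho}$. Therefore $m(s)\cdot x_0=0$. But multiplication by $m(s)$ has a left inverse in $\operatorname{End}_R(R[s])$, namely taking the quotient in Euclidean division by $m$. Hence $x_0=0$. ∎

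**Theorem 4.3.** *There is $D\in KK^{K_q}(A,\mathbb C)$ with $D\circ[r]=\chi(r)$ for all $r\in R(T)$.*

*Proof.* **Step 1: classes $D_n$.** By Proposition 4.2 there is an odd equivariant cycle $(\mathcal F,\Phi)$ over $C([0,1],c_0)$ whose fibre at $0$ is the cycle defining $x_0$ and whose fibre at $1$ is zero. Compress by the image of $1\in A$, take the real part of $\Phi$, and average it against the Haar state. These operations preserve the end fibres. So we may assume that $A$ acts unitally and that $\Phi$ is self-adjoint and invariant.

The $n$-th component of $(\mathcal F,\Phi)$ is a homotopy from $(H_{n\rho},2\Pi_{n\rho}-1)$ to zero. Since $\Pi_{n\rho}$ has finite rank, the operator $2(1+t)\Pi_{n\rho}-1$ on $C_0((-1,0],H_{n\rho})$ is a homotopy from zero to the same cycle.

Concatenating the two gives an odd cycle $(\mathcal F^n,\Phi^n)$ over $C_0(-1,1)$. Let $D_n\in KK^{K_q}(A,\mathbb C)$ correspond to it under Bott periodicity. We normalize the Bott class so that it is given by a function increasing from $-1$ to $1$.

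**Step 2: a projection representing $\mathcal E_\mu$.** Fix $\mu\in\Lambda$. Let $(u_{jl})$ be the coefficient matrix of an irreducible module in an orthonormal weight basis, chosen so that one basis vector, with index $l_0$, has weight $-\mu$. The elements $a_j=u_{jl_0}^*\in\mathcal O_\mu$ satisfy
$$\sum_ja_ja_j^*=1,\qquad\Delta(a_j)=\sum_lu_{jl}^*\otimes a_l.$$
Declaring the $a_j$ orthonormal makes their span $U$ a unitary left comodule. Multiplication $U\otimes A\to\mathcal E_\mu$ is an equivariant coisometry, with invariant support projection $p=(a_j^*a_l)_{jl}$.

In the same way, multiplication identifies $p(U\otimes H_{n\rho})$ with $H_{n\rho+\mu}$. Under this identification $p(1\otimes\Pi_{n\rho})p$ becomes
$$Q_n=\sum_ja_j\Pi_{n\rho}a_j^*.$$
This is an invariant positive contraction of finite rank. By Proposition 3.3(a), $\|Q_n-\Pi_{n\rho+\mu}\|\to0$.

**Step 3: the index.** The product $D_n\circ[e^\mu]$ corresponds to the operator $\Gamma^n=p(1\otimes\Phi^n)p$ on $p(U\otimes\mathcal F^n)$.

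The operator $(p(1\otimes\Phi)p)^2-1$ is compact on $p(U\otimes\mathcal F)$, which is a module over $C([0,1],c_0)$. So the norm of its $n$-th component tends to zero. For large $n$ we therefore have
$$\sup_{0\le t<1}\|(\Gamma^n_t)^2-1\|<\tfrac12,\qquad\|Q_n-\Pi_{n\rho+\mu}\|<\tfrac14.$$

Let $\varphi(x)=\max(-1,\min(1,2x))$. Then $\varphi(\Gamma^n)$ is a compact perturbation of $\Gamma^n$, and $\varphi(\Gamma_t^n)^2=1$ for $t\ge0$. The resulting cycle is degenerate over $[0,1)$. Its class is therefore that of its restriction to $(-1,0)$, extended by zero.

Over $(-1,0)$ the operator is $\varphi(2(1+t)Q_n-1)$ on $H_{n\rho+\mu}$. Decompose this space into eigenspaces of $Q_n$. Each eigenvalue is less than $1/4$ or greater than $3/4$.

* In the first case the operator is constantly $-1$ and contributes nothing.
* In the second case it increases from $-1$ to $1$, and contributes the Bott class times the class of the eigenspace.

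The spectral projection of $Q_n$ for $(3/4,1]$ is invariant and lies within distance $1/2$ of $\Pi_{n\rho+\mu}$. So the two projections have isomorphic ranges. We conclude that
$$D_n\circ[e^\mu]=\chi(e^{n\rho+\mu})\qquad\text{for all }n\ge n(\mu).\tag{4}$$

**Step 4: untwisting.** By (R), finitely many $e^\mu$ generate $R(T)$ over $R$. Choose $n$ so that (4) holds for all of them. By $R$-linearity, $D_n\circ[r]=\chi(e^{n\rho}r)$ for all $r\in R(T)$. Put $D=D_n\circ[[e^{-n\rho}]]$. ∎

## 5. Proof of Theorem A

From now on $K$ is simply connected and semisimple. We begin with the known $T$-equivariant statement; compare [Y].

**Lemma 5.1.** *We have $A\cong\mathbb C^N$ in $KK^T$.*

*Proof.* For $q\ne1$, the algebra $A$ has a composition series with $N$ subquotients, each the algebra of compact operators on a nonzero Hilbert space [SD, NT2]. In particular $A$ has finitely many ideals. They are $T$-invariant, because $T$ has no nontrivial finite quotient. Every projective representation of a torus lifts to a unitary representation. So each subquotient is equivariantly Morita equivalent to $\mathbb C$.

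For $q=1$, the Bruhat cells and the Thom isomorphism likewise give $N$ subquotients isomorphic to $\mathbb C$ in $KK^T$.

In both cases the extensions are equivariantly semisplit, by nuclearity and averaging. Their boundary maps vanish, by induction, because $KK_1^T(\mathbb C,\mathbb C)=0$. ∎

Using (R), choose bases $b_1,\dots,b_N$ and $b_1',\dots,b'_N$ of $R(T)$ over $R$ with $\chi(b'_ib_j)=\delta_{ij}$. Define
$$\mathsf b=([b_j])_j\in KK^G(\mathbb C^N,A),\qquad\mathsf a_0=(D\circ[[b_i']])_i\in KK^{K_q}(A,\mathbb C^N).$$
Theorem 4.3 gives $\mathsf a_0\mathsf b=1$ in $KK^{K_q}$.

By Lemma 5.1, restriction to $T$ turns $\mathsf a_0$ and $\mathsf b$ into $N\times N$ matrices over the commutative ring $R(T)$. A one-sided inverse of such a matrix is two-sided, so $\mathsf b\mathsf a_0=1$ in $KK^T$. By (K2), restriction to $T$ is injective on $KK^{K_q}(A,A)$. Hence
$$\mathsf b\text{ is invertible in }KK^{K_q}.\tag{5}$$

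Now let $L\neq T$ be a standard Levi subgroup. Theorem 4.3 for $L_q$ gives a class $D$ with $D\circ[1]=\chi(1)=1$. So $\mathbb C$ is a retract of $C(L_q/T)$ in $KK^{L_q}$. Inducing to $K_q$ shows that $C(K_q/L_q)$ is a retract of $A\cong\mathbb C^N$.

On retracts of finite sums of $\mathbb C$, the functor $KK^{K_q}(\mathbb C,-)$ to $R$-modules is fully faithful. By (K2) it sends $C(K_q/L_q)$ to $R(L)$, which is free of rank $|W/W_L|$. This proves Theorem A. ∎

## 6. Passage to the Drinfeld double

Write $S=C(K_q)$ and $\hat S=C^*(K_q)$, and let $\mathbb W\in M(S\otimes\hat S)$ be the multiplicative unitary. An element $t\in T$ is a character of $S$. We also write $t$ for the group-like unitary $(t\otimes\mathrm{id})(\mathbb W)\in M(\hat S)$.

Let $B=\mathsf D(T,\hat K_q)\subset G$ be the Borel subgroup, that is, the relative double defined as in [NV, §6]. Its function algebra $C_0(B)=C(T)\otimes\hat S$ is a quotient of $C_0(G)=S\otimes\hat S$.

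As in [NV, 3.2], a $B$-algebra is a $C^*$-algebra with a continuous coaction $\hat\delta$ of $\hat S$ and a continuous action $\tau$ of $T$ satisfying the Yetter–Drinfeld condition. Evaluated at points of $T$, this condition reads
$$\hat\delta\,\tau_t=(\operatorname{Ad}t\otimes\tau_t)\,\hat\delta.$$
This gives the following construction.

**(∗)** If $(Z,\hat\delta)$ is an $\hat S$-algebra and $g\colon T\to M(Z)$ is a strictly continuous unitary representation with $\hat\delta(g_t)=t\otimes g_t$, then $\tau=\operatorname{Ad}g$ makes $Z$ a $B$-algebra.

Let $J$ be the $B$-algebra obtained in this way from $(\hat S,\hat\Delta)$ and $g_t=t$. Then
$$J\cong\operatorname{ind}_T^B\mathbb C,\qquad A\cong\operatorname{ind}_B^G\mathbb C.\tag{6}$$
Indeed, right translation by $t$ on $C_0(B)=C(T,\hat S)$ sends $F$ to the function $t'\mapsto tF(t't)t^{-1}$. The fixed functions are $t'\mapsto t'^{-1}yt'$ with $y\in\hat S$, and evaluation at $1$ identifies them equivariantly with $J$. For the second isomorphism, the functions on $G$ that are right invariant under $\hat K_q$ form the Yetter–Drinfeld algebra $S\otimes1$. On it $T$ acts by right translation, with fixed point algebra $A$; compare [NV, §6].

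**Proposition 6.1.** *In $KK^G$ we have $A\in\operatorname{thick}(\operatorname{ind}_{K_q}^G\mathbb C)$.*

The crossed product functor in Step 1 is a simple instance of the dualities studied in [V2, Ki2].

*Proof.* **Step 1: a functor $\Theta\colon KK^{K_q}\to KK^B$.** Let $\kappa$ be the unitary antipode of $S$, and let $K_q^{\rm op}=(S,\Delta^{\rm cop})$. If $(X,\delta)$ is a $K_q$-algebra, then $(\kappa\otimes\mathrm{id})\delta$ makes $X^{\rm op}$ a $K_q^{\rm op}$-algebra. Let $\Theta(X)$ be its crossed product.

We have $C^*(K_q^{\rm op})^{\rm cop}=\hat S$. So $\Theta(X)$ is the closed span of products $g(y)j(x)$ with $y\in\hat S$ and $x\in X^{\rm op}$, where $g$ and $j$ are the canonical maps into the multiplier algebra. Its dual coaction is
$$\hat\delta(g(y)j(x))=(\mathrm{id}\otimes g)\hat\Delta(y)\,(1\otimes j(x)).$$
Applying (∗) with $g_t=g(t)$ makes $\Theta(X)$ a $B$-algebra, functorially in $X$.

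The functor $\Theta$ preserves homotopies and split extensions. If $p\in M(X)$ is a full invariant projection, then $j(p)$ is full and commutes with $g(\hat S)$. Hence $j(p)$ is $B$-invariant, and $\Theta(pXp)=j(p)\Theta(X)j(p)$. So $\Theta$ is stable as a functor to $KK^B$, and by (K1) it descends to $KK^{K_q}$.

Since $\Theta(\mathbb C)=J$, Theorem A gives $\Theta(A)\cong J^N$ in $KK^B$.

**Step 2: computing $\Theta(A)$.** The map $\kappa$ identifies $A^{\rm op}$ equivariantly with $C(K_q^{\rm op}/T)$. By (K5), $\Theta(A)$ is $\hat S$-equivariantly Morita equivalent to $C^*(T)$, where the coaction on the canonical unitaries of $C^*(T)$ is $u_t\mapsto t\otimes u_t$.

Apply (∗) to the linking algebra of this equivalence, with the unitaries $g_t\oplus u_t$. It becomes a $B$-algebra in which both corner projections are invariant. Thus $\Theta(A)\cong C^*(T)$ in $KK^B$. Here $T$ acts trivially on $C^*(T)$, since that algebra is commutative. Together with Step 1,
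$$C^*(T)\cong J^N\quad\text{in }KK^B.\tag{7}$$

**Step 3: the trivial $B$-algebra.** The map $u_t\mapsto1\otimes t$ from $C^*(T)=c_0(\Lambda)$ to $M(C_0(B))$ respects comultiplications, because $T$ is abelian. It therefore defines a homomorphism $B\to\Lambda$ and a triangulated restriction functor $KK^\Lambda\to KK^B$. This functor sends $\mathbb C$ to $\mathbb C$. It sends $c_0(\Lambda)$, with the translation action, to the $B$-algebra $C^*(T)$ in (7).

In $KK^\Lambda$ we have $\mathbb C\in\operatorname{thick}(c_0(\Lambda))$. Indeed, $C_0(\Lambda\otimes\mathbb R)$ is isomorphic to an iterated suspension of $\mathbb C$ [Ka]. Its cubical filtration has subquotients that are finite sums of suspensions of $c_0(\Lambda)$. By (7), it follows that $\mathbb C\in\operatorname{thick}(J)$ in $KK^B$.

**Step 4: induction to $G$.** Applying $\operatorname{ind}_B^G$ and (6) gives $A\in\operatorname{thick}(\operatorname{ind}_B^GJ)$. By induction in stages and Theorem A,
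$$\operatorname{ind}_B^GJ\cong\operatorname{ind}_T^G\mathbb C\cong\operatorname{ind}_{K_q}^GA\cong(\operatorname{ind}_{K_q}^G\mathbb C)^N.\qquad∎$$

### Proof of Theorem B

Let $Y_0$ be a cone of $\mathsf b\colon\mathbb C^N\to A$ in $KK^G$. By (5) it restricts to zero over $K_q$. By (K3) and Proposition 6.1, $KK^G_*(A,Y_0)=0$. Hence
$$\mathsf b_*\colon KK^G(A,\mathbb C^N)\to KK^G(A,A)\quad\text{is bijective}.\tag{8}$$
Let $\mathsf a$ be the preimage of $1_A$. Then $\mathsf b\mathsf a=1_A$, and $e=\mathsf a\mathsf b$ is an idempotent $N\times N$ matrix over $KK^G(\mathbb C,\mathbb C)$.

For $z\in KK^G(\mathbb C,\mathbb C)$ put $z_X=z\boxtimes1_X$. By (K4), every morphism $f\colon X\to Y$ in $KK^G$ or $KK^{K_q}$ satisfies
$$z_Y\circ f=z\boxtimes f=f\circ z_X.\tag{9}$$
In particular, the ring $KK^G(\mathbb C,\mathbb C)$ is commutative.

For any $N\times N$ matrix $M$ over this ring, $\mathsf b(1-e)M\mathsf a=0$. By (8), $(1-e)M\mathsf a=0$, and so $(1-e)Me=0$. Taking matrix units for $M$ shows that every entry of $1-e$ annihilates every entry of $e$.

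Put $\gamma=e_{11}$. Then $(1-e)\gamma=0$ and $(1-\gamma)e=0$, whence
$$e=\gamma e=\gamma\cdot1_N.$$
So $\gamma$ is idempotent. By (5), it restricts to $1$ over $K_q$.

Tensoring with $X$, we see that $A\boxtimes X$ is, naturally in $X$, the image of the idempotent $\gamma_X\cdot1_N$ on $X^N$. This gives natural isomorphisms
$$KK_*^G(A\boxtimes X,Y)\cong\{f\in KK^G_*(X,Y):f\gamma_X=f\}^N,$$
$$KK_*^G(X,A\boxtimes Y)\cong\{f\in KK^G_*(X,Y):\gamma_Yf=f\}^N.$$
The right-hand sides are equal by (9). The same argument applies to $K_q$-algebras $X,Y$. ∎

**Remark.** The fundamental class $D$ also lifts to $KK^G(A,\mathbb C)$. Indeed, $\mathsf a$ restricts to $\mathsf a_0$, and $1=\sum_i\chi(b_i)b'_i$. So if $\mathsf a^{(i)}$ denotes the $i$-th component of $\mathsf a$, then $\sum_i\mathsf a^{(i)}\circ[[\chi(b_i)]]$ restricts to $D$.

## 7. Proof of Corollary C

We use the formulation of [M, V1], transported to $KK^{K_q}$ by Baaj–Skandalis duality. Let $\mathcal L$ be the localizing subcategory generated by the algebras with trivial coaction. Let $\mathcal N$ consist of the algebras whose crossed product is $KK$-contractible.

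The assembly map for the coefficient algebra corresponding to $X$ is induced by a morphism $\tilde X\to X$, unique up to isomorphism, with $\tilde X\in\mathcal L$ and cone in $\mathcal N$. Trivial coefficients correspond to $X=C(K_q)$.

As in [V1], we reduce to the torus. The category $KK^T$ is generated by the algebras with trivial action; this is the dual form of the strong Baum–Connes property of $\Lambda$ [MN]. For an algebra $Z$ with trivial action, Theorem A gives
$$\operatorname{ind}_T^{K_q}Z=A\otimes Z\cong Z^N.$$
Since induction is triangulated and preserves countable sums, it takes values in $\mathcal L$. In particular $C(K_q)=\operatorname{ind}_T^{K_q}C(T)$ lies in $\mathcal L$. This proves the first assertion.

Idempotents split in $KK^{K_q}$, since it is triangulated and has countable sums. So any $X$ decomposes as $X_1\oplus X_0$, where $X_1$ and $X_0$ are the images of $\gamma_X$ and $1-\gamma_X$. By Theorem B and [NV, Theorem 3.6],
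$$X_1^N\cong A\boxtimes X\cong\operatorname{ind}_T^{K_q}\operatorname{res}X,$$
so $X_1\in\mathcal L$.

If $Z$ has trivial coaction, then $\gamma_Z=\operatorname{res}(\gamma)\otimes1_Z=1$. By (9), $KK^{K_q}(Z,X_0)=0$. The Green–Julg isomorphism [NV, 4.6] gives $KK(Z,K_q\ltimes X_0)=0$ for all $Z$, so $X_0\in\mathcal N$.

The assembly map is therefore induced by the split inclusion $X_1\to X$. ∎

## References

[Ar] Y. Arano, *Unitary spherical representations of Drinfeld doubles*, J. Reine Angew. Math. 742 (2018).

[BGN] S. Bhattacharjee, O. Giselsson, S. Neshveyev, *Cartan subproduct systems*, arXiv:2512.17690.

[Ka] G. Kasparov, *Equivariant KK-theory and the Novikov conjecture*, Invent. Math. 91 (1988).

[KL] D. Kazhdan, G. Lusztig, *Proof of the Deligne–Langlands conjecture for Hecke algebras*, Invent. Math. 87 (1987).

[Ki1] K. Kitamura, *Induced coactions along a homomorphism of locally compact quantum groups*, J. Funct. Anal. 282 (2022); arXiv:2108.01986.

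[Ki2] K. Kitamura, *Partial Pontryagin duality for actions of quantum groups on C\*-algebras*, arXiv:2210.12838.

[M] R. Meyer, *Homological algebra in bivariant K-theory and other triangulated categories II*, Tbilisi Math. J. 1 (2008).

[MN] R. Meyer, R. Nest, *The Baum–Connes conjecture via localisation of categories*, Topology 45 (2006).

[NT1] S. Neshveyev, L. Tuset, *The Dirac operator on compact quantum groups*, J. Reine Angew. Math. 641 (2010).

[NT2] S. Neshveyev, L. Tuset, *Quantized algebras of functions on homogeneous spaces with Poisson stabilizers*, Comm. Math. Phys. 312 (2012).

[NT3] S. Neshveyev, L. Tuset, *Compact Quantum Groups and Their Representation Categories*, Soc. Math. France, 2013.

[NV] R. Nest, C. Voigt, *Equivariant Poincaré duality for quantum group actions*, J. Funct. Anal. 258 (2010); arXiv:0902.3987.

[SD] J. Stokman, M. Dijkhuizen, *Quantized flag manifolds and irreducible \*-representations*, Comm. Math. Phys. 203 (1999).

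[St] R. Steinberg, *On a theorem of Pittie*, Topology 14 (1975).

[Va] S. Vaes, *A new approach to induction and imprimitivity results*, J. Funct. Anal. 229 (2005).

[V1] C. Voigt, *The Baum–Connes conjecture for free orthogonal quantum groups*, Adv. Math. 227 (2011); arXiv:0911.2999.

[V2] C. Voigt, *On the assembly map for complex semisimple quantum groups*, arXiv:1912.08646.

[VY] C. Voigt, R. Yuncken, *Equivariant Fredholm modules for the full quantum flag manifold of $SU_q(3)$*, Doc. Math. 20 (2015); arXiv:1412.3686.

[Y] M. Yamashita, *Equivariant comparison of quantum homogeneous spaces*, Comm. Math. Phys. 317 (2013); arXiv:1109.2991.
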